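\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\oo}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[B\'ezout and Severi theorems in codimension two]{B\'ezout and Severi theorems for smooth\\ subvarieties of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
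We prove that in a complex projective manifold of dimension at least four and Picard number one, any two smooth subvarieties of codimension two and large degree meet. If the manifold is embedded by the complete linear system of a generator of its Picard group, we also prove that such subvarieties are linearly normal.
\end{abstract}

\maketitle

\section{Introduction}
All our varieties are complex, projective and irreducible, and a smooth one is called a \emph{manifold}. Smooth surfaces in $\PP^4$ have three well known properties. Any two of them meet, by B\'ezout's theorem. All of them except the projected Veronese surface are linearly normal, by a theorem of Severi \cite{Se}. Those that are not of general type have bounded degree, by a theorem of Ellingsrud and Peskine \cite{EP}. The third property was extended to the smooth quadric by Arrondo and Sols \cite{AS}, and then to every smooth fourfold of Picard number one by Ciliberto and Di Gennaro \cite{CD}. The classical proofs of the first two do not extend. They use that $H^4(\PP^4)$ has rank one, and that a surface which projects isomorphically from $\PP^5$ has a degenerate secant variety. Already the quadric contains disjoint planes.

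Here we show that the first two properties nevertheless hold in large degree. More precisely, let $F$ be a manifold of dimension at least $4$ and Picard number one. Then any two submanifolds of codimension two in $F$ whose degrees exceed a constant $d_0(F)$ meet, and their intersection number is at least $1/40$ of the value predicted by B\'ezout's theorem (Theorem~\ref{bezout}). If moreover $F$ is linearly normal and $\Pic F$ is generated by the hyperplane class, then such submanifolds are linearly normal (Theorem~\ref{severi}). This applies for instance to all smooth complete intersections and all Grassmannians of dimension at least $4$.

The problem of finding conditions that force submanifolds to meet goes back to Hartshorne. He conjectured that submanifolds of complementary dimensions with ample normal bundles always do \cite[Ch.~III, \S4]{H2}; see \cite{BPS}, \cite{Pe} for partial results. Theorem~\ref{bezout} needs no assumption on the normal bundles, but it says nothing about submanifolds of small degree, so it does not prove that conjecture. On the quadric $G(1,3)$, the classes of smooth surfaces were studied in \cite{AS}, \cite{Gr}, and the surfaces obtained by projection from $G(1,4)$ were classified in \cite{AS}. We are not aware of earlier results of the above kind for an arbitrary $F$.

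Both theorems come from an inequality of Hodge index type. Let $S$ be a smooth surface of degree $d$ in a smooth fourfold of degree $s$ and Picard number one. The Hodge--Riemann relations give $S^2\ge d^2/s$. We prove an opposite inequality $S^2\le c\,d^2/s$ in large degree, with an absolute constant $c<2$, together with a version for singular fourfolds (Theorem~\ref{pinch}). The value $2$ is critical for both applications. Two orthogonal classes can both satisfy the inequality with $c=2$, and a failure of linear normality places $S$ on a fourfold of degree at least $2s$.

The method is to count forms by their order of vanishing along $S$. This goes back to Hartshorne \cite{H1}. It is also close to the proof by Jiang and Li \cite{JL} of the reverse Khovanskii--Teissier inequality of Lehmann and Xiao \cite{LX}. The Bogomolov--Miyaoka--Yau inequality is what brings the constant below $2$. For surfaces on a divisor of small degree we use the conormal section defined by its equation, as in \cite{EP}.

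\section{Preliminaries}
\subsection{Invariants}
Let $S\subset\PP^r$ be a smooth surface of degree $d\ge2$ and sectional genus $g$, with hyperplane class $H$ and canonical class $K$. The bundle $J$ of first jets of $\oo_S(1)$ is an extension of $\oo_S(1)$ by $\Omega_S(1)$, and it is generated by the linear forms. Hence $A=c_1(J)=K+3H$ is base point free. We put
\[
\ell=A\cdot H=2g-2+2d,\qquad\text{so that}\qquad d\le \ell\le d^2 .
\]
Five general linear forms generate $J$. The exact sequence
\[
0\to N^\vee\to\oo_S^{5}\to J\to0
\]
defines a globally generated bundle $N$ of rank two with $c_1(N)=A$. Its second Chern class is the number of pinch points of a general projection of $S$ to $\PP^3$, namely
\begin{equation}\label{nu}
\nu=c_2(N)=A^2-c_2(J)=K^2-c_2(S)+4K\cdot H+6d .
\end{equation}

\begin{lem}\label{bmy}
We have $2A^2\ge3\nu$ or $\nu<4\ell$.
\end{lem}
\begin{proof}
By \eqref{nu} we have $2A^2-3\nu=3c_2(S)-K^2$. By the Bogomolov--Miyaoka--Yau inequality and the classification of surfaces \cite[Ch.~VI, VII]{BHPV}, this is nonnegative unless $S$ is birationally ruled over a curve of genus $q\ge2$. In that case $K^2\le8(1-q)<4(1-q)\le c_2(S)$, so $\nu<4K\cdot H+6d<4\ell$.
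\end{proof}

\subsection{Self-intersection}
Let $F\subset\PP^r$ be a smooth fourfold of degree $s$ and Picard number one, and let $S\subset F$. By the hard Lefschetz theorem and the Lefschetz theorem on $(1,1)$-classes,
\begin{equation}\label{lef}
[S]=\frac ds H^2+p\quad\text{in }H^4(F,\QQ),
\end{equation}
where $p$ is primitive of type $(2,2)$. The intersection form is positive definite on such classes, so
\begin{equation}\label{hr}
S^2=\frac{d^2}{s}+p^2\ge\frac{d^2}s .
\end{equation}
On the other hand $S^2=c_2(N_{S/F})=c_2(F)\cdot S-K_F\cdot K+K^2-c_2(S)$. Here $c_2(F)\cdot S=O(d)$, and $K_F$ is numerically a multiple of $H$. Comparing with \eqref{nu}, we get
\begin{equation}\label{self}
S^2=\nu+O(\ell),
\end{equation}
with a constant that depends only on $F$.

\subsection{Equations of small degree}
The next lemma is a form of Castelnuovo's argument.

\begin{lem}\label{cast}
Let $S\subset Y\subset\PP^r$, where $Y$ is a variety of dimension $n\ge4$. Then some form of degree at most $c_n(d^2/\ell)^{1/(n-3)}$ vanishes on $S$ but not on $Y$. The constant $c_n$ depends only on $n$.
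\end{lem}
\begin{proof}
Let $C$ be a smooth hyperplane section of $S$, and let $\Gamma$ be a general hyperplane section of $C$. The number of conditions that $\Gamma$ imposes on $H^0(\oo_C(i))$ is $\gamma(i)=h^0(\oo_C(i))-h^0(\oo_C(i-1))$. It is nondecreasing in $i$, and $g=\sum_{i\ge1}(d-\gamma(i))$. The monodromy group of $\Gamma$ is the full symmetric group, so $\gamma(i+j)\ge\min\{d,\gamma(i)+\gamma(j)-1\}$ (see \cite[Ch.~III]{ACGH}).

Fix $t\ge1$, so that $2\le\gamma(t)\le d$. We have $\gamma(kt)=d$ for $k=\lceil (d-1)/(\gamma(t)-1)\rceil$, and therefore
\[
g\le ktd\le\frac{2td^2}{\gamma(t)-1}.
\]
If $g\ge d$, then $\ell\le4g$, and this gives $\gamma(t)\le9td^2/\ell$. If $g<d$, then $\ell<4d$, and the same bound follows from $\gamma(t)\le d$. Hence
\[
h^0(\oo_S(t))\le\sum_{i=0}^t h^0(\oo_C(i))\le(t+1)^2\gamma(t)\le 9(t+1)^3d^2/\ell .
\]
The forms of degree $t$ restrict to a space of dimension at least $\binom{t+n}{n}\ge(t+1)^n/n!$ on $Y$. So it suffices to take the least $t$ with $(t+1)^{n-3}>9\,n!\,d^2/\ell$.
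\end{proof}

\subsection{Volumes}
We recall some facts on real divisor classes on a smooth surface (see \cite[Ch.~1, 2]{La}). A big class $D$ has a Zariski decomposition $D\equiv L+\Delta$, and $\vol(D)=L^2$. The negative part is minimal: if $D\equiv G+\Delta'$ with $G$ nef and $\Delta'$ effective, then $\Delta'\ge\Delta$. The volume is continuous. It is $C^1$ on the big cone, and its derivative at $D$ in a direction $B$ is $2L\cdot B$ \cite[Thm.~A]{BFJ}. For nef classes $G,Q$ and an ample class $H$, the Hodge index theorem gives
\begin{equation}\label{hodge}
G^2\,Q^2\le(G\cdot Q)^2,\qquad (G\cdot Q)\,H^2\le2(G\cdot H)(Q\cdot H).
\end{equation}

Let $D$ be a divisor and let $D_1,\dots,D_k$ be effective divisors. Assume that the set of $t\in\mathbb R_{\ge0}^k$ for which $D-\sum t_iD_i$ is pseudoeffective is bounded. Then
\begin{equation}\label{sum}
\limsup_{m\to\infty}\frac{2}{m^{k+2}}\sum_{p\in\ZZ_{\ge0}^k}h^0\Big(mD-\sum p_iD_i\Big)\le\int_{t\ge0}\vol\Big(D-\sum t_iD_i\Big)\,dt .
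\end{equation}
Indeed, the expression on the left is the integral of $2m^{-2}h^0(mD-\sum\lfloor mt_i\rfloor D_i)$. These functions of $t$ are uniformly bounded and have uniformly bounded supports. They are nonincreasing in each $t_i$, so comparison with nearby rational points shows that their upper limit is at most the volume. Now apply Fatou's lemma.

\section{The results}
In the first two statements, $F$ is a manifold of dimension $n\ge4$ with a very ample class $H$. We put $s=H^n$ and take degrees with respect to $H$.

\begin{thm}\label{bezout}
Assume that $F$ has Picard number one. There is a number $d_0$ such that all submanifolds $X,X'\subset F$ of codimension two and of degrees $d,d'\ge d_0$ satisfy
\[
X^2\cdot H^{n-4}\le\frac{79}{40}\cdot\frac{d^2}{s},\qquad X\cdot X'\cdot H^{n-4}\ge\frac1{40}\cdot\frac{dd'}{s}.
\]
In particular $X\cap X'\ne\emptyset$.
\end{thm}

\begin{thm}\label{severi}
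Assume that $\Pic F=\ZZ H$. There is a number $d_0$ such that the restriction map
\[
H^0(F,\oo_F(H))\to H^0(X,\oo_X(H))
\]
is surjective for every submanifold $X\subset F$ of codimension two and degree at least $d_0$.
\end{thm}

The main step in both proofs is the following inequality. It holds in every degree, and the fourfold may be singular and may have any Picard number.

\begin{thm}\label{pinch}
Let $W\subset\PP^r$ be a variety of dimension $4$ and degree $w$. Every smooth surface $S\subset W$ of degree $d\ge2$ that is not contained in $\Sing W$ satisfies
\[
\nu\le\frac{65}{33}\cdot\frac{d^2}{w}+4w\ell .
\]
\end{thm}

We shall argue with sequences of smooth surfaces in a fixed smooth fourfold of Picard number one, with $d\to\infty$. The symbols $O$ and $o$ and the word ``bounded'' refer to such a sequence, whose index we omit. After passing to a subsequence we are in one of the two cases of Table 1. The second column defines the cases, and the other two columns are established in Section~\ref{cases}.

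\renewcommand{\arraystretch}{1.3}
\begin{table}[!ht]
\begin{tabular}{cccc}
\hline
Case & Growth of $\ell$ & On a divisor of bounded degree & $s\,S^2/d^2$\\
\hline
I & $\ell\ge\eta d^2$ for a fixed $\eta>0$ & yes & $1+o(1)$\\
II & $\ell=o(d^2)$ & no & between $1$ and $\frac{65}{33}+o(1)$\\
\hline
\end{tabular}
\caption{Smooth surfaces of large degree in a fourfold of Picard number one}
\end{table}

Some lower bound on the degree is necessary, as the planes in a quadric and the Veronese surface in $\PP^4$ show. Theorem~\ref{bezout} fails for $\PP^1\times\PP^3$, where surfaces in different fibres over $\PP^1$ are disjoint. We do not compute $d_0$ or classify the exceptions, and we have not tried to optimise the constants.

\begin{prob}
What is the best constant in Theorem~\ref{pinch}? Products of plane curves in $\PP^2\times\PP^2$ show that it is at least $3/2$.
\end{prob}

\section{Surfaces on threefolds and fourfolds}\label{cases}
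We first express the Hilbert function of a threefold or fourfold containing $S$ through sections on $S$. Then we treat the two dimensions in turn.

\subsection{Leading terms}
Put $N_1=\oo_S(A)$ and $N_2=N$.

\begin{lem}\label{taylor}
Let $k\in\{1,2\}$. Let $W\subset\PP^r$ be a variety of dimension $k+2$ and degree $w$, with $S\subset W$ and $S\not\subset\Sing W$. There are vector spaces $R_m$ of dimension $w\,m^{k+2}/(k+2)!+O(m^{k+1})$ as $m\to\infty$, with finite filtrations $R_m=R_m^0\supset R_m^1\supset\dots\supset0$, such that
\[
R_m^j/R_m^{j+1}\hookrightarrow H^0\big(S,\Sym^jN_k^\vee\otimes\oo_S(m+wj)\big).
\]
\end{lem}
\begin{proof}
We may assume $r\ge k+3$. General linear forms $x_0,\dots,x_{k+2},y$ map $W$ birationally onto a hypersurface $\{\Phi=0\}\subset\PP^{k+3}$ of degree $w$. A general point of $S$ is a smooth point of $W$. So we may assume that the map is a local isomorphism at this point and that $\Phi_y=\partial\Phi/\partial y$ does not vanish there. Let $R=\C[x,y]/(\Phi)$, and let $R_m^j$ consist of the elements of degree $m$ that vanish on $W$ to order at least $j$ at the general point of $S$.

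Near a general point of the affine cone $\hat S$ over $S$, the $x_i$ are analytic coordinates on the affine cone over $W$. The operators
\[
D_i=\Phi_y\,\partial_{x_i}-\Phi_{x_i}\,\partial_y
\]
are derivations of $R$ of degree $w-2$, and in these coordinates they equal $\Phi_y\,\partial/\partial x_i$. For $f\in R_m^j$ all derivatives of order less than $j$ vanish on $\hat S$. Hence
\[
(D_{i_1}\cdots D_{i_j}f)|_{\hat S}=\Phi_y^j\,\frac{\partial^jf}{\partial x_{i_1}\cdots\partial x_{i_j}}\Big|_{\hat S}.
\]
These expressions are the components of a global section of $\Sym^j(\oo_S^{k+3})\otimes\oo_S(m+(w-2)j)$, which is zero exactly when $f\in R^{j+1}_m$. At a general point the section lies in the $j$-th symmetric power of the conormal space of $\hat S$. This conormal space is the fibre of the kernel of the map $\oo_S^{k+3}\to J$ given by the $x_i$.

For $k=2$ the kernel is the subbundle $N^\vee$. For $k=1$ the map is surjective outside a finite set, so the kernel is $\oo_S(-A)$, and it is a subbundle outside that set. In both cases we obtain a global section of $\Sym^jN_k^\vee\otimes\oo_S(m+(w-2)j)$. It remains to multiply by $x_0^{2j}$.
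\end{proof}

\subsection{Surfaces on a threefold}
Let $\tau$ be the largest $t$ for which $H-tA$ is pseudoeffective on $S$. Intersecting with $H$ gives $\tau\le d/\ell$.

\begin{lem}\label{three}
Let $V\subset\PP^r$ be a threefold of degree $w$, with $S\subset V$ and $S\not\subset\Sing V$. If $w\tau<1$, then
\[
w(1-w\tau)^3\le\frac{d^2}{\ell}\Big(1-\Big(1-\frac{\tau\ell}{d}\Big)^3\Big).
\]
\end{lem}
\begin{proof}
If $R_m^j\ne R_m^{j+1}$ in Lemma~\ref{taylor}, then $j\le\tau(m+wj)$. So $m+wj\le m'$, where $m'=\lceil m/(1-w\tau)\rceil$. Thus $\dim R_m\le\sum_jh^0(m'H-jA)$. By \eqref{sum} and \eqref{hodge},
\[
w(1-w\tau)^3\le3\int_0^\tau\vol(H-tA)\,dt\le3\int_0^\tau\frac{(d-t\ell)^2}{d}\,dt .\qedhere
\]
\end{proof}

The singular locus of a threefold of bounded degree has bounded degree. So along a sequence in which $w$ is bounded, the condition $S\not\subset\Sing V$ holds for large $d$.

\begin{prop}\label{divisor}
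Let $F\subset\PP^r$ be a smooth fourfold of degree $s$ and Picard number one. Consider a sequence of smooth surfaces $S\subset F$ with $d\to\infty$, lying on prime divisors $V\subset F$ of bounded degree. Then
\[
\ell=(1+o(1))\frac{d^2}{\deg V},\qquad S^2=(1+o(1))\frac{d^2}{s},
\]
and $V$ is normal for large $d$.
\end{prop}
\begin{proof}
Write $V\equiv vH$, so that $\deg V=vs$. Fix an integer $a\ge0$ such that $T_F(a)$ is globally generated. The differential of the equation of $V$ is a map $T_F|_V\to\oo_V(V)$. The image $U$ of $H^0(T_F(a))$ in $H^0(\oo_V(V+aH))$ is a linear system with base locus $\Sing V$.

Blow up $S$ until the moving part $M$ of $U|_S$ is base point free. On $S$ the differential factors through $N_{S/F}$. So $P=M-aH$ is the class of a quotient line bundle of the pullback of $N_{S/F}$, and $S^2=(c_1(N_{S/F})-P)\cdot P$. The class $c_1(N_{S/F})-A$ is a fixed multiple of $H$. Moreover $0\le H\cdot M\le(v+a)d$ and $M^2\ge0$. Therefore
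\begin{equation}\label{am}
S^2\le A\cdot M-a\ell+O(d).
\end{equation}
As $A$ is nef, we have $A\cdot M\le(v+a)\ell$. With \eqref{hr} this gives
\[
d^2/s\le S^2\le v\ell+O(d).
\]
In particular $\tau\le d/\ell\to0$, and Lemma~\ref{three} gives $vs\ell\le(1+o(1))\,d^2\,(1-(1-\tau\ell/d)^3)$. These inequalities prove the two asymptotic formulas. They also show that $\tau\ell/d\to1$.

Since $H-\tau A$ is pseudoeffective and $M$ is nef, we have $A\cdot M\le H\cdot M/\tau$. We substitute this in \eqref{am} and use $S^2=(v+o(1))\ell$ and $\tau\ell/d\to1$. The result is
\begin{equation}\label{hm}
H\cdot M\ge(v+a-o(1))\,d .
\end{equation}

Suppose that $V$ is not normal along a subsequence. Being a divisor in a manifold, $V$ is then singular along a surface. Let $\Sigma$ and $C$ be the sections of $V$ and $S$ by a general hyperplane. Let $\tilde\Sigma$ be the minimal resolution of the normalisation of $\Sigma$, and let $\tilde C\cong C$ be the strict transform of $C$. The moving part $G$ of $U$ on $\tilde\Sigma$ is nef. The fixed part contains a curve of positive degree and does not contain $\tilde C$. Since $H\cdot M$ is the degree of the moving part of $U|_C$, we get
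\begin{equation}\label{hg}
H\cdot G\le(v+a)vs-1,\qquad H\cdot M\le G\cdot\tilde C .
\end{equation}

The dualising sheaf of $\Sigma$ is numerically $\kappa H$, with $\kappa$ bounded. The class $\kappa H-K_{\tilde\Sigma}$ is represented by an effective $\QQ$-divisor lying over $\Sing\Sigma$, because the conductor is effective and the resolution is minimal. Hence $K_{\tilde\Sigma}\cdot\tilde C\le\kappa d$. By adjunction,
\[
\tilde C^2\ge2g-2-\kappa d=(1+o(1))\frac{d^2}{vs}.
\]
Let $C_0$ and $G_0$ be the components of $\tilde C$ and $G$ orthogonal to $H$. As $H^2=vs$ on $\tilde\Sigma$, we have $|C_0^2|=o(d^2)$. As $G^2\ge0$, we have $|G_0^2|\le(H\cdot G)^2/(vs)=O(1)$. The Hodge index theorem gives $C_0\cdot G_0=o(d)$. So by \eqref{hg},
\[
H\cdot M\le G\cdot\tilde C=\frac{d}{vs}\,H\cdot G+o(d)\le\Big(v+a-\frac1{vs}+o(1)\Big)d .
\]
This contradicts \eqref{hm}.
\end{proof}

\subsection{Surfaces on a fourfold}
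The following estimate is the key point of the paper.

\begin{prop}\label{key}
Let $S$ be a smooth surface with a very ample class $H$, and put $d=H^2$. Let $N$ be a globally generated bundle of rank two on $S$, and put $A=c_1(N)$, $\ell=A\cdot H$ and $\nu=c_2(N)$. Assume that $\nu>0$ and $2A^2\ge3\nu$.
\begin{enumerate}
\item If $H^0(\Sym^jN^\vee\otimes\oo_S(m))\ne0$, then $j\nu\le m\ell$.
\item We have
\[
I:=\limsup_{m\to\infty}\frac{24}{m^4}\sum_{j\ge0}h^0\big(\Sym^jN^\vee\otimes\oo_S(m)\big)\le\frac{65}{33}\cdot\frac{d^2}{\nu}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
A very general section of $N$ vanishes on a reduced set $Z$ of $\nu$ points. None of these points lies on a curve of negative self-intersection, since there are only countably many such curves. The Koszul complex of the section gives exact sequences
\[
0\to\Sym^{j-1}N^\vee\otimes\oo_S(-A)\to\Sym^jN^\vee\to\mathcal I_Z^j\to0 .
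\]
Let $\pi\colon S'\to S$ be the blow-up of $Z$, with exceptional divisor $E$. We omit $\pi^*$ from the notation. By induction on $j$,
\begin{equation}\label{koszul}
h^0\big(\Sym^jN^\vee\otimes\oo_S(m)\big)\le\sum_{p+q=j}h^0(S',mH-pA-qE).
\end{equation}
The line bundle of class $P=A-E$ is a quotient of $\pi^*N$. So $P$ is nef, and
\[
P\cdot E=\nu,\qquad P^2=A^2-\nu\ge\nu/2 .
\]
A nonzero term in \eqref{koszul} has nonnegative intersection with $P$. This gives $m\ell\ge pA^2+q\nu\ge j\nu$, which is (1).

For (2) we put $z=\nu d/\ell^2$ and prove two bounds. The first is good when $z$ is large and the second when $z$ is small.

\smallskip
\emph{First bound.} By \eqref{koszul} and \eqref{sum},
\begin{equation}\label{double}
I\le12\iint_{t,u\ge0}\vol(H-tA-uE)\,du\,dt .
\end{equation}
Let $\tau$ be the pseudoeffective threshold of $H-tA$. For $0\le t<\tau$, let $H-tA\equiv L_t+\Delta_t$ be the Zariski decomposition on $S$, and put
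\[
\varphi=\varphi(t)=L_t^2,\qquad b=b(t)=L_t\cdot A=L_t\cdot P .
\]
Then $0<b\le\ell$ and $\varphi'=-2b$, and $\varphi$ decreases from $d$ to $0$. By \eqref{hodge} we have $A^2\varphi\le b^2$. So $\varepsilon=P^2\varphi/b^2$ satisfies $0<\varepsilon<1$.

Suppose that $H-tA-uE$ is big, with Zariski decomposition $G+\Delta'$. The class $\pi_*G$ is nef, so $\pi_*\Delta'\ge\Delta_t$. As $\Delta_t$ avoids $Z$, it follows that $\Delta'\ge\pi^*\Delta_t$. Hence $L_t-uE-G$ is numerically effective. With $y=1-u\nu/b$, we obtain
\[
G\cdot L_t\le\varphi,\qquad 0\le G\cdot P\le by .
\]
Now apply \eqref{hodge} to $G$ and the nef class $L_t+\mu(\varphi/b)P$, where $\mu\ge0$. This gives
\[
\vol(H-tA-uE)=G^2\le\varphi\cdot\frac{(1+\mu y)^2}{1+2\mu+\varepsilon\mu^2}.
\]
For $\varepsilon<y\le1$ we take $\mu=(1-y)/(y-\varepsilon)$, and the fraction becomes $1-(1-y)^2/(1-\varepsilon)$. For $0\le y\le\varepsilon$ we let $\mu\to\infty$, and it becomes $y^2/\varepsilon$. The resulting function of $y$ has integral $(2-\varepsilon)/3$ over $[0,1]$. Therefore
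\[
\int_0^\infty\vol(H-tA-uE)\,du\le\frac{b\varphi}{3\nu}(2-\varepsilon)\le\frac{b\varphi}{3\nu}\Big(2-\frac{\nu\varphi}{2\ell^2}\Big),
\]
where we used $P^2\ge\nu/2$ and $b\le\ell$. We substitute this in \eqref{double} and take $x=\varphi(t)$ as the variable of integration. Since $\varphi'=-2b$, we find
\begin{equation}\label{first}
I\le\frac2\nu\int_0^dx\Big(2-\frac{\nu x}{2\ell^2}\Big)dx=\frac{d^2}{\nu}\Big(2-\frac z3\Big).
\end{equation}
This proves (2) when $z\ge1/11$.

\smallskip
\emph{Second bound.} Assume that $z<1/11$. Let $\ell_1\ge\ell_2$ be the Harder--Narasimhan slopes of $N$ with respect to $H$. Thus $\ell_1+\ell_2=\ell$, and $\ell_1=\ell_2$ if $N$ is semistable. Put $\rho=\ell\ell_2/(\nu d)$, so that $\rho z=\ell_2/\ell\le1/2$.

We claim that $\rho\ge1/2$. If $N$ is semistable, then $\rho=1/(2z)$ and the claim is clear. Otherwise the destabilising quotient of $N$ gives, on a blow-up of $S$, a quotient line bundle $Q$ with $H\cdot Q=\ell_2$. It is nef, so \eqref{hodge} gives $\nu=(A-Q)\cdot Q\le A\cdot Q\le2\ell\ell_2/d$. This is the claim.

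Fix a large $k$ and a general curve $C\in|kH|$. If $N$ is unstable, then $N|_C$ is an extension of line bundles of degrees $k\ell_1$ and $k\ell_2$. If $N$ is semistable, then so is $N|_C$ by the theorem of Mehta and Ramanathan \cite{MR}, and so are its symmetric powers. A semistable bundle of slope $\mu$ on a curve has no sections if $\mu<0$. If $\mu\ge0$, its $h^0$ is at most $\mu+1$ times its rank. We apply this to the terms on the right of
\[
h^0\big(S,\Sym^jN^\vee\otimes\oo_S(m)\big)\le\sum_{i\ge0}h^0\big(C,\Sym^jN^\vee\otimes\oo_C(m-ik)\big)
\]
and sum over $i$. Writing $x_+=\max\{x,0\}$, we get
\[
h^0\big(\Sym^jN^\vee\otimes\oo_S(m)\big)\le\sum_{p+q=j}\Big(\frac{(md-p\ell_1-q\ell_2)_+^2}{2d}+cm\Big),
\]
with a constant $c$ independent of $m\ge1$ and $j$. By (1), only $j\le m\ell/\nu$ contributes to $I$. Hence
\[
I\le\frac{12}{d}\int_0^{\ell/\nu}\!\!\int_0^\infty(d-t\ell_1-u\ell_2)_+^2\,dt\,du=\frac{d^2}{\nu}\cdot\frac{\psi(\rho)}{1-\rho z},\qquad\psi(\rho)=\frac{1-(1-\rho)_+^4}{\rho}.
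\]
On $[1/2,1]$ we have $\psi(\rho)=4-6\rho+4\rho^2-\rho^3$, with $\psi(1/2)=15/8$ and $\psi'\le-1$. On this interval, therefore,
\[
\psi(\rho)\le\frac{15}{8}-\frac5{28}\Big(\rho-\frac12\Big)=\frac{55}{28}\Big(1-\frac\rho{11}\Big)\le\frac{55}{28}(1-\rho z).
\]
For $\rho\ge1$ we have $\psi(\rho)=1/\rho$. The product $\rho(1-\rho z)$ is at least $9/11$ if $1\le\rho\le2$, and at least $1$ if $\rho\ge2$. So in all cases $I\le\frac{55}{28}\,d^2/\nu$. As $\frac{55}{28}<\frac{65}{33}$, this proves (2).
\end{proof}

\begin{rem}
The hypothesis $2A^2\ge3\nu$ cannot be dropped. For $S=\PP^2$ and $N=T_{\PP^2}(-1)$ we have $d=\nu=A^2=1$. The $j$-th term of the sum in (2) is $(j+1)(m-j+1)(m+2)/2$ for $j\le m$, so $I=2$.
\end{rem}

\subsubsection{The proof of Theorem \ref{pinch}}
We may assume that $\nu>4w\ell$. Then $2A^2\ge3\nu$ by Lemma~\ref{bmy}, so Proposition~\ref{key} applies to $N$. Put $\theta=w\ell/\nu<1/4$. If $R_m^j\ne R_m^{j+1}$ in Lemma~\ref{taylor}, then part (1) of the proposition gives $wj\le\theta(m+wj)$. So $m+wj\le m'$, where $m'=\lceil m/(1-\theta)\rceil$. Hence
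\[
\dim R_m\le\sum_{j\ge0}h^0\big(\Sym^jN^\vee\otimes\oo_S(m')\big).
\]
Letting $m\to\infty$, part (2) gives $w(1-\theta)^4\le\frac{65}{33}\,d^2/\nu$. The theorem follows, because $\nu(1-\theta)^4\ge\nu(1-4\theta)=\nu-4w\ell$. \qed

\subsection{Intersections}
We now return to the manifold $F$ of dimension $n$.

\begin{proof}[Proof of Theorem \ref{bezout}]
Suppose that the first inequality fails for a sequence of submanifolds $X$ with $d\to\infty$. A very general linear section of $F$ of dimension $4$ is smooth, and it meets every member of the sequence transversally in a smooth connected surface $S$. It has Picard number one by the Lefschetz hyperplane theorem. So we may assume that $n=4$, and that we are in one of the cases of Table 1.

In Case I, Lemma~\ref{cast} shows that $S$ lies on a prime divisor of $F$ of bounded degree. Then $S^2=(1+o(1))d^2/s$ by Proposition~\ref{divisor}. In Case II, formula \eqref{self} and Theorem~\ref{pinch} with $W=F$ give $S^2\le(\frac{65}{33}+o(1))d^2/s$. Since $\frac{65}{33}<\frac{79}{40}$, both cases contradict the choice of the sequence.

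For the second inequality, cut $X$ and $X'$ by a general linear section of $F$ of dimension $4$. Let $p,p'$ be the primitive parts in \eqref{lef} of the two surfaces obtained. The first inequality says that $p^2\le\frac{39}{40}d^2/s$ and $p'^2\le\frac{39}{40}d'^2/s$. By the Cauchy--Schwarz inequality,
\[
X\cdot X'\cdot H^{n-4}=\frac{dd'}s+p\cdot p'\ge\frac1{40}\cdot\frac{dd'}{s}.\qedhere
\]
\end{proof}

The same argument shows that smooth surfaces rarely split in a given cover.

\begin{cor}
Let $F$ be a smooth fourfold of Picard number one, and let $f\colon W\to F$ be a finite surjective morphism of varieties of degree $e\ge2$. Then the smooth surfaces $S\subset F$ over which $f$ has a section lie on divisors of bounded degree.
\end{cor}
\begin{proof}
Otherwise there is a sequence of such surfaces for which the least degree of a divisor containing $S$ tends to infinity. Then $d\to\infty$, and $\ell=o(d^2)$ by Lemma~\ref{cast}. For large $d$ the section does not lie in $\Sing W$. Embed $W$ by $kf^*H$ for a fixed $k$. Then $W$ has degree $k^4es$, and the section has degree $k^2d$. By \eqref{nu} and \eqref{self}, its number of pinch points is $S^2+O(\ell)$. Theorem~\ref{pinch} gives $S^2\le(\frac{65}{33e}+o(1))d^2/s$, which contradicts \eqref{hr}.
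\end{proof}

\subsection{Linear normality}
Assume now that $\Pic F=\ZZ H$. In particular $H^1(\oo_F)=0$.

\begin{proof}[Proof of Theorem \ref{severi}]
Suppose that the restriction map is not surjective for a sequence of submanifolds $X$ with $d\to\infty$. If $n>4$, let $F_1\in|H|$ be very general. Then $\Pic F_1=\ZZ H$, and every $X\cap F_1$ is a manifold. Sections of $\oo_{F_1}(H)$ lift to $F$, and a section of $\oo_X(H)$ that vanishes on $X\cap F_1$ is a constant multiple of the equation of $F_1$. So the restriction map for $X\cap F_1\subset F_1$ is not surjective either. We may therefore assume that $n=4$, and we write $S=X$.

Embed $F\subset\PP^r$ by the complete system $|H|$. Choose $\sigma\in H^0(\oo_S(1))$ that does not extend to $F$. Using $\sigma$ as an extra coordinate, we embed $S$ as a surface $S^+$ in the cone $F^+\subset\PP^{r+1}$ over $F$. It avoids the vertex $x_\infty$, and it has the same invariants $d,\ell,\nu$ as $S$. We go through the two cases of Table 1.

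\smallskip
\emph{Case I.} Applying Lemma~\ref{cast} twice, we find a threefold $V^+\subset F^+$ of bounded degree that contains $S^+$. Its projection $V\subset F$ from $x_\infty$ has bounded degree and contains $S$, so it is a threefold for large $d$. By Proposition~\ref{divisor}, $V$ is normal and $\ell=(1+o(1))d^2/\deg V$. Lemma~\ref{three} for $S^+\subset V^+$ gives $\ell\le(1+o(1))d^2/\deg V^+$. Hence $\deg V^+\le\deg V$ for large $d$. On the other hand,
\[
\deg V^+=\deg(V^+\dashrightarrow V)\cdot\deg V+\mult_{x_\infty}V^+ .
\]
It follows that $x_\infty\notin V^+$ and that the projection $V^+\to V$ is finite and birational. It is an isomorphism, because $V$ is normal. So $\sigma$ extends to a section of $\oo_V(1)$.

Now $V\in|vH|$ for an integer $v\ge1$. We have $H^1(\oo_F(1-v))=0$, by Kodaira vanishing if $v\ge2$ and because $H^1(\oo_F)=0$ if $v=1$. Thus $\sigma$ extends to $F$, a contradiction.

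\smallskip
\emph{Case II.} By Lemma~\ref{cast} with $Y=F^+$, some form $f$ of degree $t=O(d/\sqrt\ell)$ vanishes on $S^+$ but not on $F^+$. Its order of vanishing along $S^+$ on $F^+$ is at most the degree $ts$ of its divisor.

Fix finitely many homogeneous generators of the module of derivations of the homogeneous coordinate ring of $F^+$. They span the tangent space at every smooth point of the affine cone. So if the order of $f$ along $S^+$ is at least $2$, one of them lowers it by exactly one. After fewer than $ts$ steps we obtain a form of degree $O(t)$ that has order one along $S^+$. A component $W$ of its divisor on $F^+$ then satisfies
\[
S^+\subset W,\qquad S^+\not\subset\Sing W,\qquad w=\deg W=O(d/\sqrt\ell).
\]

The open set $F^+\setminus\{x_\infty\}$ is the total space of $\oo_F(1)$, so its Picard group is $\ZZ H$. On this open set, $W$ is therefore the divisor of a section $\sum_i f_i\sigma^i$ of $\oo(k)$ for some $k\ge1$, with $f_i\in H^0(\oo_F(k-i))$. Thus $w=ks$.

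Suppose that $k=1$. The equation $f_0+f_1\sigma$ vanishes on $S^+$, and $\sigma$ does not extend to $F$, so the constant $f_1$ is zero. Then $S$ lies on a hyperplane section of $F$. By Proposition~\ref{divisor} this is impossible in Case II for large $d$.

Hence $w\ge2s$, and Theorem~\ref{pinch} gives
\[
\nu\le\frac{65}{66}\cdot\frac{d^2}{s}+O(d\sqrt\ell)=\Big(\frac{65}{66}+o(1)\Big)\frac{d^2}{s}.
\]
But $\nu\ge(1-o(1))d^2/s$ by \eqref{hr} and \eqref{self}. This contradiction completes the proof.
\end{proof}

If $\sigma$ has degree $m\ge2$, an equation $f_0+f_1\sigma=0$ with $f_1$ nonconstant is no longer excluded by this argument. We do not know the answer to the following question, even for $F=\PP^4$.

\begin{prob}
Let $\Pic F=\ZZ H$ and $\dim F\ge4$. Is it true for every $m$ that $H^0(\oo_F(m))\to H^0(\oo_X(m))$ is surjective for all submanifolds $X$ of codimension two whose degree is large in terms of $F$ and $m$?
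\end{prob}

\end{document}
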